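# Large systoles in every genus by adding genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s(g)$ be the largest systole of a closed orientable hyperbolic surface of genus $g$. Liu and Petri proved that $\liminf s(g)/\log g\ge 2/9$, and Cai improved the constant to $1$. Both proofs are probabilistic. We give a short deterministic proof based on the inequality $s(g_1+g_2)\ge\min\{s(g_1),s(g_2)\}$. The proof raises the constant to $4/3$, a value previously known only along a sequence of genera.

## 1. Introduction

All surfaces are closed, connected and oriented. The systole $\operatorname{sys}(X)$ is the length of a shortest non-contractible loop in $X$. Write
$$s(g)=\max\{\operatorname{sys}(X): X \text{ hyperbolic of genus } g\}.$$

**Previous results.** An area comparison gives $s(g)\le 2\log(4g-2)$. Brooks [Br] and Buser–Sarnak [BS] used congruence covers to show that $s(g)\ge\frac43\log g-O(1)$ along a sparse sequence of genera. The difficulty is to reach every genus. The known explicit lower bounds for $\liminf s(g)/\log g$ are as follows.

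| Source | Bound | Main ingredients |
|---|---|---|
| Katz–Sabourau [KS] | $19/120$ | handles attached to congruence surfaces, the Baker–Harman–Pintz prime gap theorem, a theorem on CAT($-1$) surfaces |
| Liu–Petri [LP, Theorem 1.1] | $2/9$ | a random greedy gluing of ideal triangles, a count of matrices by trace, control of the cusps, Brooks's compactification estimate |
| Cai [C] | $1$ | random gluings of pants, a Kahn–Marković estimate, negative dependence for random matchings, the lopsided Lovász local lemma |

Cai's precise bound is $s(g)\ge\log g-12\log\log g$ for large $g$.

**Results.** We first prove the following statement, which contains the Liu–Petri theorem [LP, Theorem 1.1].

**Theorem A.** *We have $s(g)\ge\frac12\log g-O(1)$. In particular, $\liminf_{g\to\infty}s(g)/\log g\ge 2/9$.*

The proof is as follows. The set of genera that admit systole at least $L$ is closed under addition. If it contains $1+h$, then, by passing to covers, it contains every $1+dh$. By division with remainder it therefore contains every integer greater than $h^2$. So one example for each $L$ suffices, and a congruence surface provides it.

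Using several congruence surfaces at once, with an elementary digit expansion, gives more.

**Theorem B.** *For all sufficiently large $g$,*
$$s(g)\ge\tfrac43\log g-26\log\log g .$$
*In particular, $\liminf_{g\to\infty}s(g)/\log g\ge 4/3$.*

Beyond basic hyperbolic geometry and covering spaces, we use only the uniformization theorem, the Arzelà–Ascoli theorem and Minkowski's convex body theorem. We use no result of the papers in the table, and we prove everything we need about congruence surfaces. The argument involves no probability, no counting of geodesics and no information about the distribution of primes. It bypasses the random models of [LP] and makes no claim about them.

**What is borrowed and what is new.** Gluing two surfaces along slits of half the systole is due to Akrout and Muetzel [AM]. They showed that it does not decrease the systole, and applied this to systolic ratios of arbitrary Riemannian metrics. Katz and Sabourau [KS] passed through singular negatively curved metrics to obtain hyperbolic ones. We make that passage using Ahlfors's proof of the Schwarz lemma [A]. Section 3 is a version of the classical construction of [Br, BS]. Buser and Sarnak also assembled surfaces of arbitrary genus from congruence surfaces, for a problem about Jacobians, using the circle method and a degenerating gluing.

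The new point is that slit gluing followed by uniformization adds the genera of *hyperbolic* surfaces with no loss of systole. The resulting proof of Theorem A is new, and so is Theorem B.

A recent preprint [BM] announces the upper bound $\operatorname{sys}(X)\le\frac43\log\operatorname{area}(X)$ in large genus. We have not verified it and do not use it. Together with Theorem B, it would give $s(g)/\log g\to4/3$.

## 2. Adding genera

For $L>0$, let $G_L$ be the set of genera of hyperbolic surfaces with systole at least $L$.

**Lemma 1.**

(a) *If $1+h\in G_L$, then $1+dh\in G_L$ for every integer $d\ge1$.*

(b) *If $g_1,g_2\in G_L$, then $g_1+g_2\in G_L$.*

*Proof.* (a) The fundamental group of a surface of genus $1+h$ surjects onto $\mathbb Z/d\mathbb Z$. The corresponding cover has genus $1+dh$, and passing to a cover does not decrease the systole.

(b) For $i=1,2$, let $X_i$ be a hyperbolic surface of genus $g_i$ and systole at least $L$. Distinct geodesic arcs in $X_i$ are never homotopic with fixed endpoints. Hence:

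> $(*)$ Two distinct geodesic arcs in $X_i$ with the same initial and terminal points have total length at least $L$. One of the arcs may be constant.

Choose any unit-speed geodesic $\sigma_i:[0,L/2]\to X_i$. By $(*)$, no shorter geodesic joins its endpoints. So $\sigma_i$ is embedded, and $\operatorname{dist}(\sigma_i(0),\sigma_i(t))=t$ for all $t$.

*Step 1: gluing.* Slit each $X_i$ open along $\sigma_i$. Glue the left bank of each slit to the right bank of the other, matching points with the same parameter $t$. The result $Y$ is a connected sum of $X_1$ and $X_2$, so it has genus $g_1+g_2$. The seam $C\subset Y$ is a circle of length $L$.

At a point of $C$ with $0<t<L/2$, two hyperbolic half-discs are glued into a disc. At each of the two remaining points, two slit discs are glued into the double cover $z\mapsto z^2$ of a hyperbolic disc, giving a cone angle of $4\pi$. Thus $Y$ is a Riemann surface with a conformal metric $\lambda|dz|$. This metric is smooth of curvature $-1$ away from the two cone points. Near each cone point it is
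$$\frac{4|z|\,|dz|}{1-|z|^4},$$
so $\lambda$ is continuous and vanishes exactly at the cone points.

*Step 2: the glued metric has systole at least $L$.* By Arzelà–Ascoli, $(Y,\lambda)$ has a shortest non-contractible loop $\gamma$. It is locally length-minimizing, so away from $C$ it is a hyperbolic geodesic.

If $\gamma$ misses $C$, it is a closed geodesic of $X_1$ or $X_2$. If $\gamma$ lies in $C$, it goes all the way around $C$. In both cases its length is at least $L$.

Otherwise $\gamma$ has a subarc $\alpha$ whose interior misses $C$ and whose endpoints lie on $C$, with parameters $t$ and $t'$, say. This is a geodesic arc in some $X_i$ from $\sigma_i(t)$ to $\sigma_i(t')$, and it is not contained in $\sigma_i$. By $(*)$,
$$\operatorname{length}(\alpha)\ge L-|t-t'|.$$
The two functions $\operatorname{dist}_{X_i}(\sigma_i(0),\cdot)$ agree along $C$, where both equal the parameter. Together they define a $1$-Lipschitz function on $Y$, which takes the values $t$ and $t'$ at the ends of $\alpha$. The rest of $\gamma$ therefore has length at least $|t-t'|$. So $\operatorname{length}(\gamma)\ge L$.

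*Step 3: uniformization does not decrease lengths.* Let $\rho|dz|$ be the smooth conformal hyperbolic metric on the Riemann surface $Y$. The ratio $\lambda/\rho$ is a continuous function on $Y$ that vanishes at the cone points, so it attains its maximum elsewhere. Near a maximum point both metrics have curvature $-1$, which means $\Delta\log\lambda=\lambda^2$ and $\Delta\log\rho=\rho^2$. At that point,
$$0\ge\Delta\log(\lambda/\rho)=\lambda^2-\rho^2 .$$
Hence $\lambda\le\rho$ everywhere. By Step 2, the hyperbolic surface $(Y,\rho)$ has systole at least $L$. ∎

## 3. Congruence surfaces

**Lemma 2.** *There are a constant $\kappa$ and, for each integer $N\ge3$, a hyperbolic surface $S_N$ of genus $1+h_N$, such that:*

(a) *$\operatorname{sys}(S_N)\ge4\log N-1$ and $h_N\le\kappa N^4$;*

(b) *if $n$ is an odd divisor of $N$, then $h_{nN}$ divides $n^3h_N$.*

Part (b) is needed only for Theorem B.

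*Proof.* Let $\mathcal O$ be the set of matrices
$$x=\begin{pmatrix}x_0+x_1\sqrt3& x_2+x_3\sqrt3\\ -x_2+x_3\sqrt3& x_0-x_1\sqrt3\end{pmatrix},\qquad x_0,x_1,x_2,x_3\in\mathbb Z.$$
It is a subring of $M_2(\mathbb R)$, it is a lattice in $M_2(\mathbb R)$, and it is closed under taking adjugates. If $x\ne0$, then
$$\det x=(x_0^2+x_2^2)-3(x_1^2+x_3^2)$$
is a nonzero integer, because the exponent of $3$ in a nonzero sum of two squares is even.

The discrete group $\Gamma=\mathcal O\cap\mathrm{SL}_2(\mathbb R)$ is cocompact. We recall the classical proof. The lattices $\mathcal OM$, for $M\in \mathrm{SL}_2(\mathbb R)$, all have the same covolume. By Minkowski's theorem, a fixed closed ball $B\subset M_2(\mathbb R)$ contains a nonzero point $xM$ of each. Then $k=\det x$ is a bounded nonzero integer, so the pair $(k,\ x\bmod k\mathcal O)$ takes finitely many values. Fix a representative $y\in\mathcal O$ of each value. For the representative of $x$ we have
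$$y^{-1}x=1+\operatorname{adj}(y)\,\frac{x-y}{k}\in\Gamma .$$
So every coset $\Gamma M$ meets one of the finitely many compact sets $y^{-1}B$, as required.

Let $\Gamma(N)=\Gamma\cap(1+N\mathcal O)$. This is the kernel of reduction modulo $N\mathcal O$, so its index in $\Gamma$ is at most $N^4$. For $x=1+Ny\in\Gamma(N)$, expanding $\det x=1$ gives
$$\operatorname{tr}y=-N\det y,\qquad\text{hence}\qquad \operatorname{tr}x=2-N^2\det y. \tag{1}$$
If $x\ne1$, then $|\operatorname{tr}x|\ge N^2-2>2$. So $x$ is hyperbolic, with translation length $\ell$ given by $2\cosh(\ell/2)=|\operatorname{tr}x|$. It follows that $e^{\ell/2}\ge N^2-3\ge\frac23N^2$, and so $\ell\ge4\log N-1$.

Thus $S_N=\Gamma(N)\backslash\mathbb H^2$ is a closed hyperbolic surface with systole at least $4\log N-1$. Its area $4\pi h_N$ is at most $N^4\operatorname{area}(\Gamma\backslash\mathbb H^2)$. This proves (a).

For (b), since $n\mid N$, the map $1+Ny\mapsto y\bmod n\mathcal O$ is a homomorphism from $\Gamma(N)$ to the additive group $\mathcal O/n\mathcal O\cong(\mathbb Z/n\mathbb Z)^4$. Its kernel is $\Gamma(nN)$. By (1), $n$ divides $\operatorname{tr}y=2y_0$. As $n$ is odd, the image lies in the subgroup $\{y_0\equiv0\}$, which has order $n^3$. So the degree $h_{nN}/h_N$ of the cover $S_{nN}\to S_N$ divides $n^3$. ∎

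## 4. Proof of Theorem A

Given a large $g$, let $N$ be the largest integer with $\kappa^2N^8<g$. Put $h=h_N$ and
$$L=4\log N-1=\tfrac12\log g-O(1).$$
By Lemma 2(a), $1+h\in G_L$ and $g>h^2$. Write $g=qh+r$ with $1\le r\le h$. Then $q\ge h\ge r$, and
$$g=(r-1)(1+h)+\bigl(1+(q-r+1)h\bigr).$$
By Lemma 1, $g\in G_L$. ∎

This completes the proof of the Liu–Petri theorem.

## 5. Proof of Theorem B

We replace division with remainder by a digit expansion. The next lemma is a crude form of the known solution of the Frobenius coin problem for geometric sequences [OP].

**Lemma 3.** *Let $a<b$ be coprime positive integers and let $m\ge0$. Every integer $T\ge b^{m+2}$ can be written as $T=\sum_{j=0}^m d_j\,a^{m-j}b^j$ with integers $d_j\ge1$.*

*Proof.* For $m=0$, take $d_0=T$. For $m\ge1$, choose $d_m\in\{1,\dots,a\}$ with $d_mb^m\equiv T\pmod a$. Since $b^2\ge a(b+1)$,
$$\frac{T-d_mb^m}{a}\ge b^m\,\frac{b^2-a}{a}\ge b^{m+1}.$$
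Apply the case $m-1$ to the integer on the left. ∎

*Proof of Theorem B.* Let $g$ be large. Let $u$ be the odd integer with $\log g\le u<\log g+2$, and put
$$v=u+2,\qquad a=u^3,\qquad b=v^3,\qquad A=h_{uv}\le\kappa v^8 .$$
The integers $a$ and $b$ are coprime. Let $m$ be the largest integer with
$$3A^2b^{m+2}\le g .$$
Since $A$ and $b$ are bounded by fixed powers of $\log g$, we have $m\ge0$. Set
$$L=4(m+2)\log u-1,\qquad w_j=a^{m-j}b^j\quad(0\le j\le m).$$

*The summands.* Let $N_j=uv\cdot u^{m-j}v^j$. Since $N_j\ge u^{m+2}$, Lemma 2(a) gives $1+h_{N_j}\in G_L$. Start at level $uv$, multiply by one factor $u$ or $v$ at a time, and apply Lemma 2(b) at each step. This shows that $h_{N_j}$ divides $Aw_j$. By Lemma 1(a),
$$1+dAw_j\in G_L\qquad\text{for all } d\ge1 \text{ and } 0\le j\le m. \tag{2}$$

*The sum.* Choose $r\in\{0,\dots,A-1\}$ with $r\equiv g-(m+1)\pmod A$. Then
$$g-(m+1)-r(1+Aw_0)=AT$$
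for an integer $T$. Both $m+1$ and $r(1+Aw_0)$ are at most $A^2b^m$, so $T\ge b^{m+2}$. By Lemma 3, $T=\sum_j d_jw_j$ with all $d_j\ge1$. Therefore
$$g=r(1+Aw_0)+\sum_{j=0}^m(1+d_jAw_j).$$
By (2) and Lemma 1(b), $g\in G_L$.

*The size of $L$.* By the maximality of $m$,
$$g<3A^2b^{m+3}\le3\kappa^2\,v^{19}\,v^{3(m+2)}.$$
Also $m+2\le\log g\le u$, so $(m+2)\log(v/u)\le 2(m+2)/u\le2$. Hence
$$s(g)\ge L\ge4(m+2)\log v-9\ge\tfrac43\log g-\tfrac{76}{3}\log v-O(1).$$
Since $\log v=\log\log g+o(1)$ and $76/3<26$, the theorem follows. ∎

## References

[A] L. V. Ahlfors, *An extension of Schwarz's lemma*, Trans. Amer. Math. Soc. 43 (1938), 359–364.

[AM] H. Akrout and B. Muetzel, *Construction of surfaces with large systolic ratio*, arXiv:1311.1449.

[BM] J. Benavides and P. Murillo, *Systole and kissing number of closed hyperbolic surfaces*, arXiv:2611.24824.

[Br] R. Brooks, *Injectivity radius and low eigenvalues of hyperbolic manifolds*, J. Reine Angew. Math. 390 (1988), 117–129.

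[BS] P. Buser and P. Sarnak, *On the period matrix of a Riemann surface of large genus*, Invent. Math. 117 (1994), 27–56.

[C] Y. Cai, *A note on surfaces with large systoles*, arXiv:2608.26660.

[KS] M. G. Katz and S. Sabourau, *Logarithmic systolic growth for hyperbolic surfaces in every genus*, arXiv:2407.02041.

[LP] M. Liu and B. Petri, *Random surfaces with large systoles*, arXiv:2312.11428.

[OP] D. C. Ong and V. Ponomarenko, *The Frobenius number of geometric sequences*, Integers 8 (2008), A33.
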